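\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\width}{\operatorname{width}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Near-Optimal Space Lower Bounds for Width and Convex Hulls\\ in Dynamic Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

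\begin{document}
\maketitle

\begin{abstract}
Without deletions, one pass and $\poly(d,\log n)$ bits suffice to approximate the convex hull of $n$ points in $\R^d$ within a factor $O(\sqrt{d\log n})$~\cite{WY22}. We show that no comparable algorithm tolerates deletions. For $(\log n)^{\omega(1)}\le d\le n^{o(1)}$, every constant $a\ge1$ and \emph{every constant number of passes}, approximating even the width of the surviving points within a factor $d^a$ takes $n^{\Theta(1/a)}$ space. For one pass, the exponent lies between $1/(\lfloor 2a\rfloor+1)$ and $1/(2a)$. When $n$ is unrestricted, one pass and $\poly(d)$ space force an approximation factor of $2^{\Omega(d/\log d)}$. Corresponding bounds follow for ellipsoidal rounding, linear programming and $\ell_p$ regression.
\end{abstract}

\section{Introduction}

This paper asks how much of the shape of a high-dimensional point set a small-space algorithm can retain when points may be deleted. In Indyk's \emph{geometric streaming model}~\cite{I04}, the input is a sequence of insertions and deletions of points of $\{-\Delta,\dots,\Delta\}^d$. We write $X$ for the set that remains at the end, and $n$ for an upper bound on $|X|$. The convex hull of $X$ is described by the function
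\[
h_X(x)=\max_{z\in X}|\ip{x}{(z,1)}|,\qquad x\in\R^{d+1},
\]
and a \emph{$c$-approximate hull} is a function $\hat h$ with $h_X\le\hat h\le c\cdot h_X$ everywhere. Such a function approximates the extent of $X$ in every direction. In particular, it approximates the \emph{width}
\[
\width(X)=\min_{\|\theta\|=1}\ \max_{z,z'\in X}\ip{\theta}{z-z'}=2\min_{\|\theta\|=1,\ s\in\R}h_X(\theta,s).
\]

These extent problems~\cite{AHV04} are well understood when there are no deletions. Agarwal and Sharathkumar~\cite{AS15} showed that polynomial space cannot approximate the width within $o(d^{1/3})$. Woodruff and Yasuda~\cite{WY22} then gave a one-pass algorithm which, for $\Delta=\poly(n)$, maintains an $O(\sqrt{d\log n})$-approximate hull in $O(d^2\log^2n)$ bits. It yields polynomial-space algorithms for ellipsoidal rounding, linear programming and $\ell_\infty$ regression; see also~\cite{MMO22}.

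With deletions, the known algorithms for the width and the hull are due to Andoni and Nguyen~\cite{AN12} and Chan~\cite{C16}. They track high moments of the point set, and their space is exponential in $d$. Among extent measures in high dimension, the one that has been settled is the diameter. Padaki, Singal and Waingarten~\cite{PSW26} proved that a $c$-approximation needs $n^{\tilde\Omega(1/c^2)}$ space, nearly matching Indyk's algorithm~\cite{I03}. For the diameter, then, deletions do limited damage: polylogarithmic space still gives a factor $O(\sqrt{\log n})$, and a second pass gives a factor $2$. To our knowledge, it was open whether the whole hull can be approximated within $\poly(d,\log n)$ in $\poly(d,\log n)$ space, in one pass or in any constant number of passes.

\subsection{Our Results}

We answer this question in the negative, and show that tracking moments is nearly the best one can do. The lower bounds hold for arbitrary randomized algorithms, on streams in which every point is inserted at most once and deleted at most once.

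\begin{theorem}[One pass]\label{thm:one}
Let $n\ge d$ and suppose $K:=\sqrt{d/(66\ln n)}\ge2$. Let $c\ge1$, and let $j\ge1$ be an integer with $K^{j+1}>40c\sqrt d$. Every one-pass algorithm that $c$-approximates the width uses $\Omega\big((n/d^2)^{1/j}/j\big)$ bits. For the least such $j$, this holds with $\Delta=\poly(c,d)$ and streams of length $O(cdn^2)$.
\end{theorem}

\begin{theorem}[Many passes]\label{thm:many}
Let $a\ge1$ and $r\ge1$, let $n$ be sufficiently large, and suppose $(\ln n)^{12r}\le d\le n$. Every $r$-pass algorithm that $d^a$-approximates the width uses $n^{\Omega(1/(ar^3))}/d^2$ bits. This holds with $\Delta=d^{O(a)}$.
\end{theorem}

For comparison, Section~\ref{sec:upper} works out what the moment method gives in high dimension.

\begin{theorem}[Upper bounds]\label{thm:upper}
Let $n\ge d\ge3$.
\begin{enumerate}
\item For $c\ge2$ and $q=\lceil\ln(3n)/(2\ln c)\rceil$, one pass and $\binom{d+q}{q}\,d\cdot\polylog(n\Delta)$ bits give a $c$-approximate hull. For $c=d^a$, this is at most $(3n)^{1/(2a)}d^2\polylog(n\Delta)$.
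\item For $a\ge1$, $r$ passes and $n^{4/(ar)}\,rd^2\polylog(n\Delta)$ bits give a $d^a$-approximate hull.
\end{enumerate}
\end{theorem}

Substituting parameters gives the following picture.
\begin{itemize}
\item \emph{The exponent.} Fix $a\ge1/2$ and let $(\log n)^{\omega(1)}\le d\le n^{o(1)}$. The one-pass space complexity of a $d^a$-approximation is between $n^{1/(\lfloor2a\rfloor+1)-o(1)}$ and $n^{1/(2a)+o(1)}$. The two exponents meet as $2a$ increases to an integer. For any constant number of passes, the complexity is $n^{\Theta(1/a)}$.
\item \emph{Polynomial space.} If $n=\poly(d)$ and $s\ge1$ is a constant, then one pass and $d^s$ bits cannot give a factor better than $n^{1/(2s)}/d^2$. Taking instead $n=\lfloor e^{d/264}\rfloor$, one pass and $\poly(d)$ bits cannot give a factor better than $2^{\Omega(d/\log d)}$.
\item \emph{Passes.} Take $\ln d=(\ln n)^{1/4}$. A $\poly(d)$-approximation in $\poly(d)$ space needs $\Omega((\log n)^{1/4}/\log\log n)$ passes, and $O(\log n)$ passes suffice. Without deletions, one pass is enough.
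\end{itemize}

The same instances are hard for the applications of~\cite{WY22}. Let $\cost_p(X)$ be the $\ell_p$ regression cost, that is, the least $\ell_p$ norm of $(\ip{x}{z})_{z\in X}$ over $x\in\R^d$ with $x_d=1$. Then $1/\cost_\infty(X)$ is the value of the linear program $\max\{x_d:|\ip{x}{z}|\le1\text{ for all }z\in X\}$.

\begin{corollary}\label{cor:apps}
The lower bounds for a $c$-approximation of the width also hold for computing an ellipsoid that contains the convex hull and lies inside it after shrinking by a factor $c$. They hold for approximating $\cost_\infty(X)$, or the linear program above, within $c/(100\sqrt d)$.

Moreover, fix $p>2$, $a\ge1$ and $\gamma\in(0,1)$. For some $n=\poly(d)$ and all large $d$, every one-pass $d^a$-approximation of $\cost_p(X)$ uses at least $d^{p/2-\gamma}$ bits.
\end{corollary}

For even $p$, the sketch of Theorem~\ref{thm:upper} approximates $\cost_p$ within a constant in $\tilde O(d^{p/2+1})$ bits. Thus, under deletions, allowing any polynomial approximation factor saves at most about a factor $d$ in space. Without deletions, $\tilde O(d^2)$ bits give a factor $\tilde O(d^{1/2-1/p})$ for every $p>2$~\cite{WY22}.

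Three gaps remain. We do not determine the one-pass exponent for every $a$. The dependence on $r$ is $r^3$ in the lower bound and $r$ in the upper bound. Finally, the streams in Theorem~\ref{thm:many} insert up to $2^{O(ad\log d)}$ points before the deletions begin, whereas those in Theorem~\ref{thm:one} have polynomial length.

\subsection{Related Work}

\textbf{Lower bounds for dynamic geometric streams.} The diameter bounds of~\cite{KPSW25,PSW26} pass through a reduction from streaming to linear sketching~\cite{LNW14}, and assume correctness on streams of unbounded length. Giliberti and Hajiaghayi~\cite{GH26} recently obtained a polynomial bound for every constant factor on streams of linear length. We use no reduction to sketching. Instead we use a two-party game in which one player inserts and the other deletes, as Dark and Konrad~\cite{DK20} did for matchings. The closest separation in the number of passes that we know of is also for matchings, where a constant-factor approximation takes one pass without deletions and $\Theta(\log\log n)$ passes with them~\cite{ABKNS25}.

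\textbf{Subspace sketches.} Li, Wang and Woodruff~\cite{LWW21} showed that a data structure estimating $\|Ax\|_p$ within a constant factor needs $\tilde\Omega(d^{p/2})$ bits. Static bounds of this kind cannot go past the factor $\sqrt d$, which John's ellipsoid achieves. Lower bounds for streams that update single entries of a matrix do not apply to our model either, since here a point arrives and leaves as a whole.

\textbf{Borrowed tools.} Associating a polymatroid with a message is standard in index coding; see~\cite{BKL13}. The fact that a random sample has few violators is familiar from Clarkson's algorithm~\cite{C95}. We also use round elimination~\cite{MNSW98} and correlated sampling~\cite{H09}. The new part is the geometric amplification argument described next, and its recursive form.

\subsection{Technical Overview}

Fix a large set of random points in $\R^d$. Alice inserts a random number of copies of each. Bob deletes them all, except for copies of the points in a set $A$ sampled from a thin slab with a random normal vector. The instance may or may not also retain a few typical points. These lie far outside the slab and so decide the width. Alice sends $S$ bits without knowing the slab.

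Let $\rho(C)$ be the entropy of her message given her input outside $C$. This is a polymatroid of rank at most $S$. The marginal $\rho(W\mid A)=\rho(W\cup A)-\rho(A)$ measures what Bob learns about the points of $W$ when those of $A$ are unknown to him. For a linear sketch, $\rho(C)$ is essentially the dimension of the span of the columns indexed by $C$. So we say informally that $A$ \emph{spans} $W$ if $\rho(W\mid A)\ll1$. In~\cite{PSW26}, the central claim is that a random ball spans a typical point. We need the same for a random slab, with a far larger gap.

\paragraph{Tilting a Slab.} If $A$ consists of $m$ samples from a slab, one more sample from that slab has expected marginal at most $S/m$, by symmetry. Now let $y$ lie $K$ times further from the central hyperplane than the slab allows. Tilt the slab towards $y$ until it contains $y$. Every other sampled point is nearly orthogonal to $y$, so the tilt moves it by only $O(K\sqrt{\log n/d})$ times the thickness of the slab. For $K\approx\sqrt{d/\log n}$, the sample of the tilted slab therefore lies in a slight thickening of the original one. Because the slab is random, $y$ is a typical point of the tilted slab. Hence $y$ also has marginal $O(S/m)$.

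\paragraph{Amplifying the Gap.} One tilt gives a gap of about $\sqrt d$, which is the insertion-only barrier. But a marginal of $O(S/m)$ is so small that $A$ spans a whole \emph{sample} of about $m/S$ points from the $K$-times thicker slab. Spanning is transitive, so we may repeat the argument from that sample, which never has to appear in the stream. Each factor $S$ in the number of points buys a factor $K$ in thickness, and $n\approx S^j$ points give a gap $K^j$. This matches the moment method: tensors of degree $q$ take space $S\approx d^q$ and give a factor $n^{1/(2q)}=d^{j/2}$.

\paragraph{More Passes.} A second pass defeats a single slab, since the first pass can learn it by sampling. We replace the slab by a thin tube around a random subspace, and place a smaller hard instance in the directions in which the tube is thin. The tube's points have almost no extent in those directions, so they do not affect the answer. They do span all surviving points of the smaller instance. Consequently, the two players can sample the first message together without communicating, which eliminates it. Two details make the recursion work. The thin directions must be few compared with the ambient dimension, so that tilting still works. Also, Bob may only delete what Alice inserted, which biases the players' inputs; random offsets in the numbers of copies hide this bias.

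\section{Preliminaries}

An $r$-pass algorithm reads the stream $r$ times and keeps at most $S\ge1$ bits between updates. Its random bits and its computation are free. It \emph{$c$-approximates} a quantity $f$ if, on every stream with $|X|\le n$, its output lies in $[f(X),cf(X)]$ with probability at least $2/3$. The empty set has width $0$. Norms are Euclidean, entropies are in bits, and $\TV$ is the total variation distance. We write $\hat z=z/\|z\|$, and identify a subspace with the orthogonal projection onto it.

\begin{definition}
A \emph{polymatroid} on $[N]$ is a monotone submodular function $\rho\colon2^{[N]}\to\R$ with $\rho(\emptyset)=0$. Its \emph{rank} is $\rho([N])$. We write $\rho(B\mid A)=\rho(A\cup B)-\rho(A)$.
\end{definition}

By submodularity, $\rho(B\mid A)$ is nonincreasing in $A$. Adding elements one at a time then gives
\begin{align}
\rho(B\mid A)&\le\textstyle\sum_{y\in B}\rho(y\mid A),\label{eq:sub}\\
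\rho(C\mid A)&\le\rho(C\mid B)+\rho(B\mid A),\label{eq:tri}\\
\textstyle\sum_{y\in A}\rho(y\mid A\setminus\{y\})&\le\rho(A).\label{eq:loo}
\end{align}

\begin{definition}[Tubes]
Given $z_1,\dots,z_N\in\R^D$ and a $k$-dimensional subspace $P$, let
\[
T_P(\tau)=\{i\in[N]:\|P\hat z_i\|\le\tau\}.
\]
An \emph{$\eta$-sample} of a set keeps each element independently with probability $\eta$. For a uniformly random $P$, the probability that $i\in T_P(\tau)$ does not depend on $z_i$. We denote it by $\nu(\tau)$, with $D$ and $k$ understood. It is also the probability that $i\in T_P(\tau)$ for a fixed $P$ and a Gaussian $z_i$.
\end{definition}

For $D\ge k+2$, the density of $\|P\hat z_i\|$ on $[0,1]$ is proportional to $s^{k-1}(1-s^2)^{(D-k-2)/2}$. The second factor is nonincreasing, so $\nu(\lambda\tau)\le\lambda^k\nu(\tau)$ for $\lambda\ge1$. In particular,
\begin{equation}\label{eq:vol}
\nu\big((1+1/k)\tau\big)\le e\,\nu(\tau)\qquad\text{and}\qquad\nu(\tau)\ge\tau^k\quad\text{for }\tau\le1.
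\end{equation}

\begin{fact}[See, e.g.,~\cite{B97,DS01}]\label{fact:conc}
A uniformly random unit vector $\theta\in\R^m$ satisfies $\Pr[|\theta_1|>\tau]\le2e^{-m\tau^2/2}$. An $m\times d$ standard Gaussian matrix with $m\ge d$ has all its singular values in $[\sqrt m-\sqrt d-\tau,\ \sqrt m+\sqrt d+\tau]$, where each of the two bounds fails with probability at most $e^{-\tau^2/2}$. A standard Gaussian vector in $\R^d$ has norm above $2\sqrt d$ with probability at most $e^{-d/2}$.
\end{fact}

\begin{fact}[Correlated sampling~\cite{H09}]\label{fact:corr}
Suppose two players with shared randomness hold distributions $Q$ and $Q'$ on a finite set. Without communicating, each can draw a sample from their own distribution so that the two samples differ with probability at most $2\TV(Q,Q')$.
\end{fact}

\section{Lower Bound}

We first prove a communication lower bound, and deduce the streaming bounds from it in Section~\ref{sec:stream}. Fix positive integers $n,d,S,j,t$ with $t$ odd, and a real $K\ge2$. Here $t$ is the number of messages and $j$ is the number of amplification steps. Set
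\[
L=2\ln n,\qquad\eps=\frac1{100t},\qquad\Lambda=\frac{5jS}{\eps^2},\qquad\sigma=K^{-j-1}.
\]
Starting from $R_{-1}=1$, define for $0\le\ell\le t$ the integers
\[
w_\ell=8d\,(4\Lambda^j)^\ell,\qquad M_\ell=w_\ell R_{\ell-1}/\eps,\qquad R_\ell=R_{\ell-1}+M_\ell.
\]
At level $\ell$ of the construction, $w_\ell$ bounds the expected number of indices that survive, $M_\ell$ is the range of the random offsets, and $R_\ell$ bounds the number of copies of a point. We call the parameters \emph{admissible} if there are integers $1=d_0<d_1<\dots<d_t=d$ with
\begin{equation}\label{eq:dim}
d_\ell\ge33K^2L\,d_{\ell-1}\min\{d_{\ell-1},2L\}\qquad\text{for all }\ell\in[t],
\end{equation}
and if
\begin{equation}\label{eq:size}
100\,w_tR_{t-1}\le n.
\end{equation}
In that case we let $N=\lceil n\,\sigma^{-d_{t-1}}\rceil$.

Below we define distributions $\calD_\ell^0$ and $\calD_\ell^1$ on triples $(z,u,v)$. Both players see the points $z=(z_1,\dots,z_N)$, Alice sees $u\in\Z^N$, and Bob sees $v\in\Z^N$. In an \emph{$\ell$-message protocol}, they alternately send $\ell$ messages of $S$ bits. The last message goes to Bob, who outputs a bit. So Alice speaks first if $\ell$ is odd, and Bob speaks first if $\ell$ is even. The \emph{advantage} of a protocol is its probability of outputting $1$ under $\calD_\ell^1$ minus that under $\calD_\ell^0$.

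\begin{theorem}\label{thm:comm}
For admissible parameters, every randomized $t$-message protocol has advantage at most $0.16$ on $(\calD_t^0,\calD_t^1)$.
\end{theorem}

\paragraph{Description of the Hard Distribution.} Let $\mu_\ell$ be the law of a sum of $\ell+1$ independent integers, uniform in $\{0,\dots,M_0-1\},\dots,\{0,\dots,M_\ell-1\}$ respectively. Along with the inputs, we generate a set $W\subseteq[N]$ that neither player sees.

\begin{definition}[Hard Distribution $\calD_\ell^b$]\label{def:hard}
At level $0$, draw independent standard Gaussians $z_1,\dots,z_N\in\R$, a uniformly random set $B\subseteq[N]$ of size $8d$, and a uniformly random $o\in\{0,\dots,M_0-1\}^N$. Set $u=o+b\cdot\mathbf 1_B$, $v=o$ and $W=B$.

At level $\ell\ge1$, write $k=d_{\ell-1}$ and $D=d_\ell$. Draw $(z',u',v',W')$ from level $\ell-1$, and continue with fresh randomness.
\begin{enumerate}
\item Draw standard Gaussian vectors $g_1,\dots,g_N\in\R^{D-k}$ and a uniformly random $D\times D$ orthogonal matrix $O$. Let $z_i=O(z_i',g_i)$ and $P=O(\R^k\times\{0\})$.
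\item Let $A$ be an $\eta$-sample of $T_P((1+1/k)\sigma)$, where $\eta=w_{\ell-1}\Lambda^j/(N\nu(\sigma))$. Set $W=W'\cup A$.
\item Draw a uniformly random $o\in\{0,\dots,M_\ell-1\}^N$ and $\xi\sim\mu_{\ell-1}^N$. Set
\[
(u_i,v_i)=(o_i,o_i)+\begin{cases}(u_i',v_i')&\text{if }i\notin A,\\(\xi_i,0)&\text{if $i\in A$ and $\ell$ is odd,}\\(R_{\ell-1},\xi_i)&\text{if $i\in A$ and $\ell$ is even.}\end{cases}
\]
\end{enumerate}
\end{definition}

We have $\eta\le1$ by \eqref{eq:vol}, \eqref{eq:size} and the choice of $N$. Note that the values $\xi_i$ always go to the player who speaks first.

\begin{claim}\label{clm:inv}
The following hold at every level $\ell$, for both values of $b$.
\begin{enumerate}
\item[(a)] For all $i$, $0\le v_i\le u_i\le R_\ell$ and $u_i-v_i\le R_{\ell-1}$. Outside $W$ we have $u_i=v_i$.
\item[(b)] The $z_i$ are independent standard Gaussians in $\R^{d_\ell}$, and $\Pr[i\in W\mid z]\le w_\ell/N$. If $\ell\ge1$, then $P$ is uniform and independent of $z$, and $\Pr[i\in W'\mid z,P]\le w_{\ell-1}/N$.
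\item[(c)] Let $\omega\sim\mu_\ell^N$ be independent of $(z,W)$. The laws of $(z,W,u)$ and of $(z,W,v)$ are both within total variation distance $\eps$ of the law of $(z,W,\omega)$.
\end{enumerate}
\end{claim}

\begin{proof}
Item (a) is immediate by induction. For (b), level $0$ is clear. At level $\ell\ge1$, rotation invariance shows that $z$ is standard Gaussian and independent of $O$. Given $z'$, the set $W'$ is independent of $(g,O)$, which gives the bound for $W'$. By \eqref{eq:vol}, $\Pr[i\in A\mid z]\le e\,w_{\ell-1}\Lambda^j/N$. Adding the two bounds gives at most $w_\ell/N$.

For (c), let $\omega$ be the sum of the offset vectors $o$ of levels $0,\dots,\ell$. It has law $\mu_\ell^N$, is independent of $(z,W)$, and equals $u$ outside $W$. Condition on all the randomness except the offset $o$ of level $\ell$. Then $u-o$ and $\omega-o$ are fixed vectors in $[0,R_{\ell-1}]^N$ that agree outside $W$. So $u$ and $\omega$ are uniform on two translates of a box of side $M_\ell$, and their laws are within $|W|R_{\ell-1}/M_\ell$. The expectation of this quantity is at most $\eps$. The same argument applies to $v$.
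\end{proof}

\paragraph{A Thin Tube Spans the Smaller Instance.} The main step says that no polymatroid of small rank can see $W'$ past $A$. The polymatroid may depend arbitrarily on the points, but not on the subspace $P$.

\begin{lemma}[Main Lemma, proved in Section~\ref{sec:main}]\label{lem:main}
Fix $\ell\in[t]$, and let $z,P,W',A$ be as in Definition~\ref{def:hard}. Let $\rho$ be a polymatroid on $[N]$ of rank at most $S$ that is determined by $z$. Then $\E[\rho(W'\mid A)]\le\eps^2$.
\end{lemma}

\paragraph{Eliminating a Message.} Applying Lemma~\ref{lem:main} to the polymatroid of the first message lets the players sample that message together.

\begin{lemma}[Proved in Section~\ref{sec:elim}]\label{lem:elim}
Let $\ell\in[t]$. If an $\ell$-message protocol has advantage $\gamma$ on $(\calD_\ell^0,\calD_\ell^1)$, then some $(\ell-1)$-message protocol has advantage at least $\gamma-16\eps$ on $(\calD_{\ell-1}^0,\calD_{\ell-1}^1)$.
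\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
At level $0$, Bob's view $(z,v)$ is independent of $b$, so a protocol without messages has advantage $0$. By Lemma~\ref{lem:elim}, a $t$-message protocol has advantage at most $16t\eps=0.16$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:main}}\label{sec:main}

Write $k=d_{\ell-1}$, $D=d_\ell$, $w=w_{\ell-1}$ and $\kappa=\min\{k,2L\}$. For $s\in[j]$, let
\[
\sigma_s=K^{-s-1},\qquad m_s=w\Lambda^s,\qquad\eta_s=\frac{m_s}{N\nu(\sigma_s)}\le1,
\]
and let $A_s$ be an $\eta_s$-sample of $T_P((1+1/k)\sigma_s)$, each drawn with its own coins. We take $A_j=A$. The other samples are smaller and come from thicker tubes, and they exist only in the analysis. Conditions \eqref{eq:dim} and \eqref{eq:size} imply
\begin{equation}\label{eq:cons}
D-k\ge32K^2Lk\kappa\qquad\text{and}\qquad e^L=n^2\ge\max\{k,\ 6m_j^2\}.
\end{equation}

\begin{lemma}[Tilting]\label{lem:tilt}
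Let $s\in[j]$ and $0<\tau\le2K\sigma_s$, and let $y\in[N]$ be a uniformly random index. Then
\[
\E\big[\rho(y\mid A_s)\ \big|\ y\in T_P(\tau)\big]\le\frac{5S}{3m_s}.
\]
\end{lemma}

\begin{proof}
The event $y\in T_P(\tau)$ has probability $\nu(\tau)$ for every value of $(z,y)$. Conditioning on it therefore leaves the law of $(z,y)$ unchanged, and affects only the law of $P$ given $(z,y)$. We couple this conditioned subspace with a tilted one.

Draw a uniformly random unit vector $f$ orthogonal to $z_y$, and a uniformly random $(k-1)$-dimensional subspace $P_\circ$ orthogonal to $z_y$ and $f$. For $\alpha\in[0,\pi/2]$, put
\[
a_\alpha=\hat z_y\sin\alpha+f\cos\alpha,\qquad b_\alpha=\hat z_y\cos\alpha-f\sin\alpha,\qquad P_\alpha=P_\circ\oplus\operatorname{span}(a_\alpha).
\]
Then $\|P_\alpha\hat z_y\|=\sin\alpha$, and $b_\alpha$ is orthogonal to $P_\alpha$. The law of $P_\alpha$ is invariant under the orthogonal maps that fix $z_y$. These maps act transitively on the $k$-dimensional subspaces with a given value of $\|P\hat z_y\|$. Hence we can draw random angles $\alpha$ and $\alpha'$, independently of everything else, such that
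\begin{itemize}
\item $P=P_\alpha$ is a uniform subspace conditioned on $y\in T_P(\tau)$, and
\item $P'=P_{\alpha'}$ is a uniform subspace conditioned on $y\in T_{P'}(\sigma_s)$.
\end{itemize}
The angle $\phi=\alpha-\alpha'$ satisfies $|\sin\phi|\le\max\{\sin\alpha,\sin\alpha'\}\le2K\sigma_s$. Let $A'$ be the $\eta_s$-sample of $T_{P'}(\sigma_s)\setminus\{y\}$ drawn with the same coins as $A_s$. Since marginals are nonincreasing and at most $S$,
\begin{equation}\label{eq:split}
\E[\rho(y\mid A_s)]\le\E[\rho(y\mid A')]+S\cdot\Pr[A'\not\subseteq A_s].
\end{equation}

To bound the first term, let $C$ be an $\eta_s$-sample of $T_{P''}(\sigma_s)$ for an unconditioned uniform subspace $P''$. The coin of $y$ is independent of $C\setminus\{y\}$, so \eqref{eq:loo} gives
\[
S\ge\E\sum_{i\in C}\rho(i\mid C\setminus\{i\})=N\eta_s\nu(\sigma_s)\,\E\big[\rho(y\mid C\setminus\{y\})\ \big|\ y\in T_{P''}(\sigma_s)\big]=m_s\E[\rho(y\mid A')].
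\]

To bound the second term, fix $i\ne y$. The point $z_i$ is independent of $(z_y,f,P_\circ,\alpha,\alpha')$. Conditioned on $i\in A'$, its components in $P'$ and in the orthogonal complement of $P'$ have uniformly random directions, and $\|P'\hat z_i\|\le\sigma_s$. By Fact~\ref{fact:conc}, except with conditional probability $4e^{-L}$,
\[
|\ip{a_{\alpha'}}{\hat z_i}|\le\sigma_s\sqrt{\kappa/k}\qquad\text{and}\qquad|\ip{b_{\alpha'}}{\hat z_i}|\le\sqrt{\frac{2L}{D-k}}\le\frac1{4K\sqrt{k\kappa}}.
\]
(The first bound always holds when $\kappa=k$.) In that case $|\sin\phi|\cdot|\ip{b_{\alpha'}}{\hat z_i}|\le\sigma_s/(2\sqrt{k\kappa})$. Using $a_\alpha=a_{\alpha'}\cos\phi+b_{\alpha'}\sin\phi$, we get
\[
\|P\hat z_i\|^2=\|P'\hat z_i\|^2-\ip{a_{\alpha'}}{\hat z_i}^2+\ip{a_\alpha}{\hat z_i}^2\le\sigma_s^2\Big(1+\frac1k+\frac1{4k\kappa}\Big)\le\Big(1+\frac1k\Big)^2\sigma_s^2,
\]
and so $i\in A_s$. Since $\E|A'|\le m_s$, a union bound and \eqref{eq:cons} give $\Pr[A'\not\subseteq A_s]\le4m_se^{-L}\le2/(3m_s)$. Substituting both bounds in \eqref{eq:split} proves the lemma.
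\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
By \eqref{eq:tri},
\begin{equation}\label{eq:chain}
\rho(W'\mid A_j)\le\rho(W'\mid A_1)+\sum_{s=2}^j\rho(A_{s-1}\mid A_s).
\end{equation}
For $s\ge2$, let $\tau=(1+1/k)\sigma_{s-1}\le2K\sigma_s$. By \eqref{eq:sub}, \eqref{eq:vol} and Lemma~\ref{lem:tilt},
\[
\E[\rho(A_{s-1}\mid A_s)]\le N\eta_{s-1}\nu(\tau)\,\E\big[\rho(y\mid A_s)\ \big|\ y\in T_P(\tau)\big]\le e\,m_{s-1}\cdot\frac{5S}{3m_s}\le\frac{5S}\Lambda.
\]

For the first term of \eqref{eq:chain}, take $\tau=2K\sigma_1=2/K$. Almost every point lies in this tube. Indeed, applying Fact~\ref{fact:conc} to each vector of an orthonormal basis of $P$, and then \eqref{eq:cons},
\[
1-\nu(\tau)\le2k\,e^{-2D/(K^2k)}\le2k\,e^{-64L}\le\frac1{3m_1}.
\]
Given $(z,P)$, the set $W'$ is independent of $A_1$ and contains each index with probability at most $w/N$, by Claim~\ref{clm:inv}(b). So \eqref{eq:sub} and Lemma~\ref{lem:tilt} give
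\[
\E[\rho(W'\mid A_1)]\le w\,\E[\rho(y\mid A_1)]\le w\Big(\frac{5S}{3m_1}+\frac S{3m_1}\Big)=\frac{2S}\Lambda.
\]
The total in \eqref{eq:chain} is at most $5jS/\Lambda=\eps^2$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:elim}}\label{sec:elim}

By averaging, we may assume that the protocol is deterministic. Call the player who sends the first message the \emph{speaker}. For fixed $z$, let $\Phi(\cdot)$ be the first message as a function of the speaker's input. Let $o$ be the offset of level $\ell$, let $\omega\sim\mu_{\ell-1}^N$ be independent of everything else, and define
\[
\rho(C)=H\big(\Phi(o+\omega)\ \big|\ o,\ \omega_{[N]\setminus C}\big).
\]
This function is determined by $z$, vanishes on the empty set, and is at most $S$. For $i\notin C$, independence of the coordinates gives
\[
\rho(i\mid C)=H(\omega_i)-H\big(\omega_i\ \big|\ \Phi(o+\omega),\ o,\ \omega_{[N]\setminus(C\cup\{i\})}\big),
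\]
which is nonnegative and nonincreasing in $C$. So $\rho$ is a polymatroid.

For fixed $(z,o)$, a vector $x$ and a set $C$, let $Q_x^C$ be the law of $\Phi(o+\tilde x)$. Here $\tilde x$ is obtained from $x$ by replacing the coordinates in $C$ with independent samples from $\mu_{\ell-1}$. The marginal $\rho(W'\mid A)$ is a conditional mutual information, and equals the expectation over $(o,\omega)$ of the relative entropy of $Q_\omega^A$ with respect to $Q_\omega^{A\cup W'}$. Pinsker's inequality, Jensen's inequality and Lemma~\ref{lem:main} give
\[
\E\big[\TV(Q_\omega^A,Q_\omega^{A\cup W'})\big]\le\sqrt{\E[\rho(W'\mid A)]}\le\eps.
\]
The triple $(z,o,A)$ is generated from $z'$ and fresh randomness. So by Claim~\ref{clm:inv}(c) at level $\ell-1$, replacing $\omega$ with $u'$ or with $v'$ raises this expectation by at most $\eps$. Moreover $Q_{u'}^{A\cup W'}=Q_{v'}^{A\cup W'}$, because $u'$ and $v'$ agree outside $W'$. Therefore, for both values of $b$,
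\begin{equation}\label{eq:close}
\E\big[\TV(Q_{u'}^A,Q_{v'}^A)\big]\le4\eps.
\end{equation}

We now describe the new protocol on input $(z',u',v')$. Using shared randomness, the players carry out steps 1 and 2 of Definition~\ref{def:hard} and draw $o$. Both now know $z$, $A$ and $o$, so Alice knows $Q_{u'}^A$ and Bob knows $Q_{v'}^A$. Each draws a first message from their own distribution by correlated sampling. The speaker then privately draws $(\xi_i)_{i\in A}$ from its law under $\mu_{\ell-1}^A$, conditioned on $\Phi$ producing the message that the speaker drew. Both players form their level-$\ell$ inputs as in step 3, and run the remaining $\ell-1$ messages of the original protocol.

The constructed input has law exactly $\calD_\ell^b$, and the speaker's sample is the true first message on that input. By Fact~\ref{fact:corr} and \eqref{eq:close}, the other player draws the same message except with probability $8\eps$. When they agree, the output is that of the original protocol. So the probability of outputting $1$ changes by at most $8\eps$ for each $b$, and the advantage drops by at most $16\eps$.\qed

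\subsection{Streaming Lower Bounds from Theorem~\ref{thm:comm}}\label{sec:stream}

It remains to turn the inputs into a stream and to check that $b$ controls the width. We work on a grid $\lambda\Z^d$, which we identify with $\Z^d$ by scaling.

\begin{lemma}\label{lem:geom}
Suppose the parameters are admissible and $40\sqrt d\,\sigma<1$. From an input drawn from $\calD_t^b$, Alice can form a sequence of insertions and Bob a sequence of deletions, without communication. The resulting stream inserts each point at most once, deletes only points that are present, has length $O(tn^2\sigma^{-d_{t-1}})$, and has $\Delta=O(\sqrt d/\sigma^2)$. There is a uniformly distributed unit vector $\theta$ such that, with probability at least $0.98$, we have $|X|\le n$ and:
\begin{itemize}
\item if $b=0$, then $|\ip\theta x|\le5\sqrt d\,\sigma$ for all $x\in X$;
\item if $b=1$, then $\width(X)\ge1/4$.
\end{itemize}
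\end{lemma}

\begin{proof}
By \eqref{eq:dim} and \eqref{eq:size}, we have $d\ge264\ln n$ and $R_t\le2tn$. Let $\lambda=\sigma/(NR_t)^{1/d}=\Omega(\sigma^2)$. Every cube of side $2\sigma$ contains at least $NR_t$ points of $\lambda\Z^d$. So the players can greedily assign to each index $i$ its own $R_t$ grid points within distance $\sqrt d\,\sigma$ of $z_i$, which we call the \emph{copies} of $z_i$. If $\|z_i\|>2\sqrt d$, they place its copies near the origin instead. Alice inserts the first $u_i$ copies of $z_i$, and Bob deletes the first $v_i$. The stream is legal by Claim~\ref{clm:inv}(a), and its length and coordinates are as stated.

Only indices in $W$ have surviving copies, so $|X|\le|W|R_{t-1}$. By Markov's inequality and \eqref{eq:size}, this exceeds $n$ with probability at most $0.01$. By Claim~\ref{clm:inv}(b) and Fact~\ref{fact:conc}, all $i\in W$ have $\|z_i\|\le2\sqrt d$ except with probability $w_te^{-d/2}\le n^{-100}$. Assume that neither failure occurs.

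Let $z_i^{(\ell)}$ be the $i$-th point at level $\ell$, and let $A^{(\ell)}$ be the set $A$ of level $\ell$. Each $z_i^{(\ell-1)}$ is an orthogonal projection of $z_i^{(\ell)}$, written in suitable coordinates. So $z_i^{(0)}=\ip\theta{z_i}$ for a unit vector $\theta$ that does not depend on $i$. This vector is uniformly distributed because the last matrix $O$ is.

If $b=0$, every index with a surviving copy lies in some $A^{(\ell)}$, and hence
\[
|\ip\theta{z_i}|\le\|z_i^{(\ell-1)}\|\le2\sigma\|z_i^{(\ell)}\|\le4\sqrt d\,\sigma.
\]
Passing to a copy adds at most $\sqrt d\,\sigma$.

If $b=1$, every $i\in B$ outside the sets $A^{(\ell)}$ has a surviving copy. The set $B$ is independent of $z$ and of these sets. It meets one of them with probability at most $8dw_t/N\le10^{-4}$, where we used \eqref{eq:size} and $R_{t-1}\ge M_0\ge800d$. Split $B$ into $4d$ pairs $\{i,i'\}$. The vectors $(z_i-z_{i'})/\sqrt2$ form a $4d\times d$ standard Gaussian matrix, whose least singular value is at least $\sqrt d/2$ except with probability $e^{-d/8}$. In that case, every unit vector has inner product at least $1/4$ in absolute value with some row. So the points indexed by $B$ have width at least $\sqrt2/4$. Passing to copies loses at most $2\sqrt d\,\sigma<1/20$, which leaves more than $1/4$.
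\end{proof}

\begin{lemma}\label{lem:stream}
Let $t=2r-1$ and $c\ge1$, and suppose that \eqref{eq:dim} holds and $K^{j+1}>40c\sqrt d$. If an $r$-pass algorithm $c$-approximates the width with $S$ bits, then \eqref{eq:size} fails.
\end{lemma}

\begin{proof}
Otherwise the parameters are admissible. The players run the algorithm on the stream of Lemma~\ref{lem:geom} by exchanging its memory, which takes $2r-1$ messages. With probability at least $0.98$, the width is at most $10\sqrt d\,\sigma<1/(4c)$ when $b=0$, and at least $1/4$ when $b=1$. Bob outputs $1$ if the estimate is at least $1/4$. The advantage is at least $1/3-0.04$, which contradicts Theorem~\ref{thm:comm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Take $t=1$. Condition \eqref{eq:dim} reads $d\ge66K^2\ln n$, which holds by the choice of $K$. By Lemma~\ref{lem:stream},
\[
n<100\,w_1R_0=O(d^2\Lambda^j),\qquad\text{where }\Lambda=5\cdot10^4\,jS.
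\]
Hence $S=\Omega((n/d^2)^{1/j}/j)$. For the least valid $j$ we have $1/\sigma=K^{j+1}\le40cd$, so Lemma~\ref{lem:geom} gives the stated length and grid size.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
We may assume $a\le\ln n$, since the bound is trivial otherwise. Take $t=2r-1$, $K=d^{1/(4t)}$ and $j=\lceil4t(a+1)\rceil$. For large $n$, we have $K\ge2$ and $K^{j+1}>40d^{a+1/2}$. Also,
\[
(67K^2L^2)^t\le\sqrt d\,(\ln n)^{3t}\le d.
\]
So \eqref{eq:dim} holds with $d_\ell=\lceil66K^2L^2\rceil^\ell$ for $\ell<t$. Since $R_\ell\le200t\,w_\ell R_{\ell-1}$, Lemma~\ref{lem:stream} gives
\[
n<100\,w_tR_{t-1}\le100\,(200t\,w_t)^{t+1}=100\,\big(1600\,td\,(4\Lambda^j)^t\big)^{t+1}.
\]
Here $j=O(ar)$ and $\Lambda=O(ar^3S)$, with $a,r\le d$. Taking logarithms, $\ln n=O(ar^3\ln(dS))$, which is the claimed bound. Finally, $1/\sigma\le d^{a+2}$, so $\Delta=d^{O(a)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
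The width of the ellipsoid is a $c$-approximation of $\width(X)$.

For regression, consider the instances of Lemma~\ref{lem:geom}. If $b=1$, then $\cost_p(X)\ge1/8$, because every feasible $x$ has $\|x\|\ge1$. If $b=0$, then $|\theta_d|\ge1/(100\sqrt d)$ with probability at least $0.99$, and the feasible vector $\theta/\theta_d$ shows that $\cost_p(X)\le500\,d\,\sigma\,n^{1/p}$. So the proof of Lemma~\ref{lem:stream} applies to any algorithm that approximates $\cost_p$ within $c/(100\sqrt d\,n^{1/p})$. Taking $p=\infty$ gives the claims about $\cost_\infty$ and the linear program.

For finite $p$, fix an integer $j>2p(a+2)/\gamma$, and let $n=\lceil d^{2+j(p-\gamma)/2}\rceil$ and $c=100\,d^{a+1/2}n^{1/p}$. Then $c=O(d^{j/2-1/2})$, while $K^{j+1}/\sqrt d=d^{j/2-o(1)}$ for the $K$ of Theorem~\ref{thm:one}. That theorem's proof now gives $S=\Omega(d^{(p-\gamma)/2}/j)$, which exceeds $d^{p/2-\gamma}$ for large $d$.
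\end{proof}

\section{Upper Bound}\label{sec:upper}

This section proves Theorem~\ref{thm:upper}. The ideas are known. The first algorithm combines the moment method of~\cite{AN12} with the random signs of~\cite{AMS99}, and the second applies outlier removal in the style of~\cite{DV04} to moments.

\subsection{Preliminaries}

Write $\bar z=(z,1)$, and let $\varphi(z)$ be the vector of all monomials of degree $q$ in the coordinates of $\bar z$. Its length is $m=\binom{d+q}q\le(d+1)d^{q-1}$. For every $x\in\R^{d+1}$ there is a vector $\psi(x)$ with $\ip x{\bar z}^q=\ip{\psi(x)}{\varphi(z)}$ for all $z$.

\begin{fact}[\cite{AMS99}]\label{fact:ams}
If $Z=\sum_i\chi_ia_i$ for $4$-wise independent uniform signs $\chi_i$, then $Z^2$ has mean $F=\sum_ia_i^2$ and variance at most $2F^2$.
\end{fact}

\begin{fact}[\cite{W68,VC71}]\label{fact:vc}
Consider events indexed by $x\in\R^{d+1}$. Suppose that for each outcome, whether the event indexed by $x$ occurs is determined by the signs of two polynomials in $x$ of degree at most $2q$. Then the events have VC dimension $O(d\log(2q))$. Hence, with probability at least $0.9$, $O(d\log(2q))$ independent outcomes estimate the probabilities of all the events within $0.1$.
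\end{fact}

\subsection{Proof of Theorem~\ref{thm:upper}}

\paragraph{One Pass.} For a $4$-wise independent sign function $\chi$ on the grid, maintain $\sum_{z\in X}\chi(z)\varphi(z)$. This sum is linear in the updates, and can be stored modulo $2n\Delta^q+1$. From it we can evaluate $Z(x)=\sum_{z\in X}\chi(z)\ip x{\bar z}^q$ for any $x$.

Let $Y(x)$ be the average of $Z(x)^2$ over $32$ independent sign functions, and let $F(x)=\sum_{z\in X}\ip x{\bar z}^{2q}$. By Fact~\ref{fact:ams} and Chebyshev's inequality, $F(x)/2\le Y(x)\le3F(x)/2$ with probability at least $3/4$. By Fact~\ref{fact:vc}, with probability at least $0.9$, the median $\tilde Y$ of $O(d\log(2q))$ independent copies of $Y$ satisfies these bounds for all $x$ at once. Since $h_X^{2q}\le F\le n\,h_X^{2q}$, the function $\hat h=(2\tilde Y)^{1/(2q)}$ satisfies
\[
h_X\le\hat h\le(3n)^{1/(2q)}h_X\le c\,h_X.
\]
The space is $md\cdot\polylog(n\Delta)$. For $c=d^a$, we have $d^{q-1}\le(3n)^{1/(2a)}$.

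\paragraph{Many Passes.} Let $c=d^a$, $q=\lceil2\ln n/(ar\ln d)\rceil$ and $X_1=X$. In pass $i$, compute $|X_i|$ and $\Sigma_i=\sum_{z\in X_i}\varphi(z)\varphi(z)^\top$ exactly. Stop if $X_i$ is empty. Otherwise, with $\Sigma_i^+$ the pseudoinverse, define
\[
X_{i+1}=\big\{z\in X_i:\varphi(z)^\top\Sigma_i^+\varphi(z)>c^{2q}/|X_i|\big\}.
\]
The stored matrices and counts determine whether an update affects $X_{i+1}$, so the next pass can be carried out.

The values $\varphi(z)^\top\Sigma_i^+\varphi(z)$ over $z\in X_i$ sum to at most $m$. Hence $|X_{i+1}|<|X_i|\,m/c^{2q}\le|X_i|\,d^{-aq/2}$, and no point remains after $r$ passes. Let $F_i(x)=\psi(x)^\top\Sigma_i\psi(x)/|X_i|$. This is the average of $\ip x{\bar z}^{2q}$ over $X_i$, so $F_i\le h_X^{2q}$. By Cauchy--Schwarz, every $z\in X_i\setminus X_{i+1}$ has $\ip x{\bar z}^{2q}\le c^{2q}F_i(x)$. So $\hat h=c\max_iF_i^{1/(2q)}$ is a $c$-approximate hull. The space is $rm^2\polylog(n\Delta)$, and $m^2\le(d+1)^2n^{4/(ar)}$.\qed

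\end{document}
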